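\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem*{problem}{Problem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\Sph}{\mathbb S}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IS}{\mathrm{IS}}
\newcommand{\IE}{\mathrm{IE}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\red}[1]{\langle #1\rangle}
\newcommand{\Sus}{\Sigma^\infty_+}

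\title{Which cohomology theories have an intersection version?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\subsection*{Intersection cohomology and other cohomology theories}

Intersection cohomology agrees with ordinary cohomology on manifolds, and keeps on
singular spaces much of what ordinary cohomology loses. It is the cohomology of a
sheaf, it satisfies Poincar\'e duality, and on a complex variety it computes the
cohomology of every small resolution \cite{GM}. M.~Goresky and R.~MacPherson put the
following question at the head of their list of problems \cite[Problem 1]{Problems}.

\begin{problem}[after Goresky and MacPherson]
Are there theories that stand to K-theory, to cobordism or to homotopy as
intersection homology stands to homology?
\end{problem}

This is one of the questions that motivate S.~Douteau's homotopy theory of stratified
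spaces \cite{Douteau}. Another is Problem 11 of the same list, on the representability
of intersection cohomology. The foundations have since been developed in \cite{DW} and
\cite{Haine}. D.~Chataur and D.~Tanr\'e have solved Problem 11, and they ask in turn
whether a perversity and an infinite loop space determine a generalized intersection
cohomology \cite{CT}. In this text we determine the spectra for which such a theory
exists.

\subsection*{On earlier work}

Several constructions are known, and each of them gives something up.
\begin{itemize}
\item M.~Banagl associates an intersection theory to any spectrum, after tensoring its
coefficients with $\mathbb Q$ \cite{BanaglQ}.
\item The spaces of P.~Gajer \cite{Gajer} and the intersection spaces of M.~Banagl
\cite{BanaglIS} can be fed to any cohomology theory. Their ordinary homology, however,
is not intersection homology in general; see the discussion in \cite{CST}.
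\item C.~Debord and J.-M.~Lescure obtain a duality for pseudomanifolds in the K-theory
of noncommutative algebras \cite{DL}.
\item For algebraic varieties, T.~P\u{a}durariu defines graded intersection K-groups
as subquotients of those of a resolution \cite{Pad}. C.~Hone and G.~Williamson extract
a canonical summand from the direct image along a resolution, with coefficients in
suitably finite ring spectra \cite{HW}. Both constructions start from a resolution of
the whole variety.
\end{itemize}
Intersection bordism is discussed as an open problem by C.~Rourke and B.~Sanderson
\cite{RS}. Steenrod operations raise the perversity \cite{Goresky}, which suggests that
the $k$-invariants of a spectrum stand in the way. We know of no earlier criterion on
the spectrum.

\subsection*{Main results}

The problem does not come with axioms, so we impose as few as we can. We keep the local
nature of intersection cohomology: an \emph{extension} of a spectrum $E$ to a
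pseudomanifold $X$ is a sheaf of spectra on $X$ which is constant with value $E$ on the
regular part. Something must distinguish the intersection version among all extensions,
and there are two natural candidates (Definition \ref{def:ext}).
\begin{itemize}
\item An extension is \emph{of type $\bar p$} if it has an Atiyah--Hirzebruch filtration
whose layers are Deligne's sheaves for the perversity $\bar p$.
\item On a complex variety, it is \emph{compatible with small resolutions} if it computes
the $E$-cohomology of a small resolution over every open set that has one.
\end{itemize}
Both lead to the same answer. Let $\bar m$ be the lower middle perversity.

\begin{theointro}\label{thm:A}
Let $E$ be a spectrum, and let $\bar p$ be a perversity such that
$2\le\bar p(c)\le c-4$ for at least one $c$, for instance a middle perversity. The
following assertions are equivalent.
\begin{enumerate}
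\item $E$ is a product of Eilenberg--Mac Lane spectra.
\item $E$ has an extension of type $\bar p$ to every compact pseudomanifold.
\item $E$ has an extension of type $\bar m$ to every complex projective variety.
\item $E$ has an extension compatible with small resolutions to every complex
projective variety.
\end{enumerate}
\end{theointro}

Thus having an intersection version characterizes ordinary cohomology. There is none for
stable cohomotopy, complex cobordism, K-theory or any Morava K-theory of finite positive
height. No finiteness, connectivity or product is assumed on $E$. The extensions are
chosen one space at a time, and they are not required to be functorial, topologically
invariant or self-dual.

The obstruction cannot be seen near any single point. We use varieties which are locally
the product of a smooth variety and the threefold $xy=z^\ell-w^\ell$, where $\ell$ is a
prime. They have small resolutions locally, and the monodromy permutes these through a
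cyclic group of order $\ell$. We show that the local models can be glued only if the
transfer of the corresponding covering acts on $E$ as multiplication by $\ell$
(Theorem \ref{thm:obs}). We conclude with the following result of stable homotopy theory.

\begin{theointro}\label{thm:B}
Suppose that, for every prime $\ell$ and every $m\ge1$, the transfer of the covering
$S^{2m-1}\to S^{2m-1}/\mu_\ell$ acts on $E$ as multiplication by $\ell$, in the sense of
Definition \ref{def:trivial}. Then $E$ is a product of Eilenberg--Mac Lane spectra.
\end{theointro}

In a fixed dimension, only small primes matter. The next theorem replaces the rational
coefficients of \cite{BanaglQ} by the inversion of finitely many primes. A precise
statement is Theorem \ref{thm:exist}.

\begin{theointro}\label{thm:C}
Let $N$ be divisible by all primes $\ell\le(n+3)/2$. For every spectrum $E$ and every
perversity $\bar p$, the spectrum $E[1/N]$ has a canonical extension of type $\bar p$ to
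every pseudomanifold of dimension at most $n$. It is topologically invariant, it
satisfies Poincar\'e duality whenever intersection cohomology over $\Z[1/N]$ does, and
for $\bar p=\bar m$ it is compatible with small resolutions.
\end{theointro}

For the theories named in the problem, this range is almost the best possible.

\begin{theointro}\label{thm:D}
Let $E$ be the sphere spectrum, $MU$, $KO$ or $K$, and let $d,N\ge1$. Consider either of
the following properties: $E[1/N]$ has an extension of type $\bar m$, or one compatible
with small resolutions, to every projective variety of complex dimension $d$. The
property holds if $N$ is divisible by all primes $\ell\le d+1$. It fails unless $N$ is
divisible by all primes $\ell\le d-3$.
\end{theointro}

\subsection*{Some questions}

Three points are not settled here.
\begin{itemize}
\item Theorem \ref{thm:A} leaves out the perversities that stay within distance $1$ of the
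zero perversity or of the top perversity. Some exception is needed, since the cohomology
of the normalization is an extension of type $\bar 0$ of any spectrum.
\item Theorem \ref{thm:D} leaves open the primes between $d-2$ and $d+1$.
\item We treat homotopy only in its stable form. Which unstable homotopy types have an
intersection version?
\end{itemize}

\subsection*{Reader's guide}

Section \ref{sec:def} contains the definitions and the case of Eilenberg--Mac Lane
spectra. In Section \ref{sec:obs} we compute the obstruction and deduce Theorem
\ref{thm:A} from Theorem \ref{thm:B}. Theorems \ref{thm:C} and \ref{thm:D} are proved in
Section \ref{sec:exist}. The proof of Theorem \ref{thm:B} involves no stratified space,
and is deferred to Appendix \ref{sec:app}.

\section{Extensions of a spectrum to a pseudomanifold}\label{sec:def}

We first collect what we need about sheaves of spectra and Deligne's sheaf. We then define
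the two kinds of extensions, and construct them for ordinary cohomology.

\subsection{Sheaves of spectra}

Pseudomanifolds are topological and second countable, with no stratum of codimension one.
Perversities are those of Goresky and MacPherson. We write $U$ for the regular part. A
complex variety has the classical topology, and its regular part is its smooth locus.

We write $\Sph$ for the sphere spectrum, $E^M$ for the spectrum of maps from a spectrum
$M$ to $E$, and $E^T=E^{\Sus T}$ for a space $T$. A spectrum is a product of
Eilenberg--Mac Lane spectra if and only if it admits an $H\Z$-module structure. This holds
if and only if its Hurewicz map is split injective in every degree.

Sheaves are taken in the $\infty$-categorical sense. Sheaves of $H\Z$-modules are identified
with complexes of sheaves, with $H^i=\pi_{-i}$. We write $\tau^{\le k}$ for the cohomological
truncation of a complex and $\tau_{\ge t}$ for the connective covers of a spectrum. On a
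pseudomanifold of dimension $n$ we use the following facts; see
\cite[\S\S7.2.1, 7.2.3, 7.3.1]{HTT}, \cite[Appendix A]{HA} and \cite{Volpe}.
\begin{itemize}
\item[(S1)] Equivalences are detected on stalks.
\item[(S2)] If all the stalks of $F$ are $a$-connective, the sections of $F$ over any open
set are $(a-n)$-connective. Hence $F=\lim F_s$ for any tower under $F$ such that the
connectivity of the stalks of the fibres of $F\to F_s$ tends uniformly to infinity.
\item[(S3)] For a proper map $f$, proper base change holds, and
$(f_*F)\wedge E\simeq f_*(F\wedge E)$.
\item[(S4)] On a manifold, locally constant sheaves are the same as local systems of spectra.
\end{itemize}

\subsection{Deligne's sheaf}

We write $\IC_{\bar p}$ for Deligne's sheaf with integer coefficients, normalized so that
$\IC_{\bar p}|_U=\Z_U$; see \cite{GM} and \cite[Chapter V]{Borel}. It is constructible, and
it is independent of the stratification up to a canonical isomorphism. At a point of a
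stratum of codimension $c$ with link $L$, its stalk is
$\tau^{\le\bar p(c)}R\Gamma(L;\IC_{\bar p})$. In particular, each stalk is represented by a
complex of finitely generated free groups in degrees $0,\dots,n$.

A resolution $f\colon Y\to V$ of a complex analytic space is \emph{small} if, for all $r>0$,
the fibres have dimension at least $r$ only in complex codimension greater than $2r$. In
that case $Rf_*\Z\simeq\IC_{\bar m}$ \cite[\S6.2]{GM}.

\begin{defin}\label{def:ext}
Let $E$ be a spectrum and $X$ a pseudomanifold of dimension $n$. An \emph{extension} of $E$
to $X$ is a sheaf of spectra $F$ on $X$, with an equivalence between $F|_U$ and the constant
sheaf $E_U$.

It is \emph{of type $\bar p$} if there is a tower
$\dots\to F_{t+1}\to F_t\to\dots\to F$, $t\in\Z$, which restricts on $U$ to the tower of the
$\tau_{\ge t}E$, and such that:
\begin{itemize}
\item there are equivalences $F_t/F_{t+1}\simeq\Sigma^t\,\IC_{\bar p}\otimes^L\pi_tE$
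extending the evident ones on $U$;
\item the stalks of $F_t$ are $(t-n)$-connective, and those of $F/F_t$ have no homotopy in
degrees $\ge t$.
\end{itemize}
If $X$ is a complex variety, the extension is \emph{compatible with small resolutions} if
$F|_V\simeq f_*E_Y$ for every open set $V\subset X$ and every small resolution
$f\colon Y\to V$.
\end{defin}

\begin{remark}
An extension of type $\bar p$ has a spectral sequence
$H^s(X;\IC_{\bar p}\otimes^L\pi_tE)\Rightarrow\pi_{t-s}\Gamma(X;F)$. One could replace
$\IC_{\bar p}\otimes^L\pi_tE$ by Deligne's sheaf with coefficients in $\pi_tE$. The two agree
on the spaces of Section \ref{sec:obs}, whose links have torsion-free homology, so the
obstruction found there is the same.
\end{remark}

\begin{prop}\label{prop:EM}
A product of Eilenberg--Mac Lane spectra has an extension of type $\bar p$ to every
pseudomanifold, for every $\bar p$. On a complex variety, the one of type $\bar m$ can be
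taken compatible with small resolutions.
\end{prop}

\begin{proof}
Choose an $H\Z$-module structure on $E$. Put $F=\IC_{\bar p}\otimes_{H\Z}E$ and
$F_t=\IC_{\bar p}\otimes_{H\Z}\tau_{\ge t}E$. The bounds on stalks follow from those of
$\IC_{\bar p}$. For a small resolution $f$, (S3) gives
$f_*E\simeq Rf_*\Z\otimes_{H\Z}E\simeq\IC_{\bar m}\otimes_{H\Z}E$.
\end{proof}

\section{The transfer as an obstruction}\label{sec:obs}

In Section \ref{sub:spaces} we introduce the test spaces and state the obstruction theorem.
Its proof has two halves. In Section \ref{sub:split}, an extension is shown to split a map of
local systems on the singular stratum. In Section \ref{sub:transfer}, this splitting is shown
to kill the transfer. Theorem \ref{thm:A} follows in Section \ref{sub:proofA}.

\subsection{A threefold singularity and its twisted forms}\label{sub:spaces}

Fix a prime $\ell$, and put $G=\mu_\ell$ and $\zeta=e^{2\pi i/\ell}$. Let $\Sp^{BG}$ be the
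$\infty$-category of spectra with a $G$-action. Given a $G$-covering $\widetilde B\to B$, an
object of $\Sp^{BG}$ defines a local system on $B$, whose pullback to $\widetilde B$ is
constant.

Write $G_+$ for $\Sus G$, and $\epsilon\colon G_+\to\Sph$ for the augmentation. The object
$G_+$ is self-dual, and is both induced and coinduced from the trivial subgroup. So the group
of maps $\Sph\to G_+$ in $\Sp^{BG}$ is infinite cyclic, generated by the dual $\tr$ of
$\epsilon$. The \emph{transfer} is
\[
[G]=\epsilon\circ\tr\in\pi_0\End_{\Sp^{BG}}(\Sph)=\pi^0(BG).
\]
Its underlying map has degree $\ell$.

\begin{defin}\label{def:trivial}
The transfer \emph{acts on $E$ as $\ell$ over $B$} if $\ell-[G]$ induces the zero endomorphism
of the constant local system $E$ on $B$. Equivalently, the composite of
$\ell-[G]\colon\Sus B\to\Sph$ with the unit $\Sph\to\End(E)$ is null.
\end{defin}

Consider
\[
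X_0=\{(x,y,z,w)\in\C^4\mid xy=z^\ell-w^\ell\},\qquad U_0=X_0\setminus\{0\},\qquad
A=X_0\cap\{w=1\}.
\]
The generator $g$ of $G$ acts by $z\mapsto\zeta z$, and $\iota\colon A\to U_0$ is the
inclusion. Two further actions, of $\R_{>0}$ and of the circle, commute with $G$:
\begin{equation}\label{eq:actions}
r\cdot(x,y,z,w)=(r^{\ell/2}x,r^{\ell/2}y,rz,rw),\qquad
e^{i\theta}\cdot(x,y,z,w)=(e^{i\ell\theta}x,y,e^{i\theta}z,e^{i\theta}w).
\end{equation}
The first identifies $X_0$ with the open cone on the closed oriented $5$-manifold
$L_0=U_0/\R_{>0}$. The function $w$ is a submersion on $U_0$, because the differential of
$xy-z^\ell$ vanishes only where $x=y=z=0$.

The singularity has a classical small resolution $Y_0\to X_0$ \cite{Brieskorn}. It is the
closure of the graph of the rational maps $[x:\prod_{j\le k}(z-\zeta^jw)]$ to $\mathbb P^1$,
for $1\le k<\ell$. Its exceptional fibre is a chain of $\ell-1$ projective lines, to which
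$Y_0$ is homotopy equivalent. The action of $G$ does not lift to $Y_0$.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item The $G$-space $A$ contains the join $S^1*G$, with $S^1$ fixed by $G$, and the inclusion
is a homotopy equivalence.
\item The homology of $L_0$ is free, and lies in degrees $0,2,3,5$. The map $A\to L_0$ is an
isomorphism on homology in degrees $\le2$, and $A\to Y_0$ is an isomorphism on homology in all
degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling $x$ and $y$ with $xy$ fixed retracts $A$ onto its subset $|x|=|y|$. The argument of
$x$ identifies this subset with the quotient of $S^1\times\C$ that collapses the circles over
the points $z\in\mu_\ell$. Retracting $\C$ onto the star $\{z^\ell\in[0,1]\}$ leaves $\ell$
discs with a common boundary, that is, $S^1*G$. In particular $A$ is homotopy equivalent to a
wedge of $\ell-1$ spheres of dimension $2$.

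The subset $\{w\in\R_{\ge0}\}$ of $L_0$ is a compact $4$-manifold with interior $A$. By the
circle action, its complement is $A\times(0,2\pi)$. Duality gives
$H_i(L_0,A)\simeq H^{5-i}(A)$, so $H_i(A)\to H_i(L_0)$ is onto for $i\le2$. On the other hand,
$U_0$ is the complement in $Y_0$ of a subset of real codimension $4$, so
$H_i(U_0)\simeq H_i(Y_0)$ for $i\le2$. Thus $H_2(A)\to H_2(L_0)$ is a surjection between free
groups of rank $\ell-1$, hence an isomorphism. The remaining homology of $L_0$ is given by
Poincar\'e duality.
\end{proof}

We now twist over the lens space $B_m=S^{2m-1}/G$. The first family of test spaces consists of
the quasi-projective varieties
\[
X(\ell,m)=\bigl(X_0\times(\C^m\setminus\{0\})\bigr)/G .
\]
They have dimension $m+3$, and their singular locus $(\C^m\setminus\{0\})/G$ is homotopy
equivalent to $B_m$. For the second family, let $2\le k\le c-4$. Let $G$ act on
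$L=L_0\times S^{k-2}\times S^{c-4-k}$ through the first factor, and put
\[
X(\ell,m,c,k)=(\mathring{c}L\times S^{2m-1})/G,
\]
where $\mathring cL$ is the open cone. This pseudomanifold has one singular stratum $B_m$, of
codimension $c$. Replacing the cone by the suspension embeds it as an open subset of a compact
pseudomanifold.

\begin{theo}\label{thm:obs}
The transfer acts on $E$ as $\ell$ over $B_m$ in each of the following cases.
\begin{enumerate}
\item $E$ has an extension to $X(\ell,m)$ which is of type $\bar m$, or which is compatible
with small resolutions.
\item $E$ has an extension of type $\bar p$ to $X(\ell,m,c,k)$, where $k=\bar p(c)$.
\end{enumerate}
\end{theo}

\begin{proof}
In each case, Proposition \ref{prop:split} shows that $\iota^*\colon E^{U_0}\to E^A$ has a
section as a map of local systems on $B_m$. We conclude by Proposition \ref{prop:transfer}.
\end{proof}

\subsection{From an extension to a splitting}\label{sub:split}

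\begin{prop}\label{prop:split}
Under any of the hypotheses of Theorem \ref{thm:obs}, the map of local systems
$\iota^*\colon E^{U_0}\to E^A$ on $B_m$ has a section.
\end{prop}

\begin{proof}
The test space $X$ is a bundle of cones over its singular stratum $B\simeq B_m$. Let $L$ be the
link, $c=\dim L+1$, and let $i\colon B\to X$ and $j\colon U\to X$ be the inclusions. For any
spectrum $E'$, the sheaf $i^*j_*E'_U$ is the local system $(E')^L$.

Let $F$ be the given extension, and let $M\to\Sus L$ be a map of $\Sp^{BG}$, with $M$ a finite
spectrum. We obtain a map of sheaves on $B$,
\[
\rho\colon i^*F\longrightarrow i^*j_*j^*F\simeq E^L\longrightarrow E^M .
\]
If $\rho$ is an equivalence, then $E^L\to E^M$ has a section, and by (S4) this is a section of
local systems. By (S1), it is enough to examine the stalk of $\rho$ at each point $b\in B$.

\emph{Extensions compatible with small resolutions.} Here $L=L_0$, and we take $M=\Sus A$. The
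point $b$ has a neighbourhood isomorphic to the product of $X_0$ and a ball, and the product of
$Y_0$ and the ball is a small resolution of it. Hence $F_b\simeq E^{Y_0}$. The map
$F_b\to E^{U_0}$ is the restriction along $U_0\subset Y_0$, followed by the effect of some
automorphism of the constant sheaf $E$ on the regular part of the neighbourhood. Such an
automorphism acts on $E^{U_0}$ and on $E^A$, compatibly with $\iota^*$. So $\rho_b$ is the
restriction $E^{Y_0}\to E^A$ followed by an equivalence. It is an equivalence by Lemma
\ref{lem:top}.

\emph{Extensions of type $\bar p$.} Put $k=\bar p(c)$. Call $M\to\Sus L$ a \emph{$k$-truncation}
if it is an isomorphism on integral cohomology in degrees $\le k$ and if $H^s(M)=0$ for $s>k$.
We claim that $\rho$ is then an equivalence.

Indeed, $\rho_b$ is a map of towers $(F_t)_b\to(\tau_{\ge t}E)^M$. Since $B$ is the only singular
stratum, the induced map on the $t$-th layer is a suspension of
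\[
\tau^{\le k}R\Gamma(L;\Z)\otimes^L\pi_tE\longrightarrow R\Gamma(M;\Z)\otimes^L\pi_tE,
\]
which is an equivalence. So $\rho_b$ is an equivalence on $F_t/F_u$ for all $t<u$. As
$u\to+\infty$, both $(F_u)_b$ and $(\tau_{\ge u}E)^M$ become arbitrarily connective. As
$t\to-\infty$, the homotopy of $(F/F_t)_b$ and of $(E/\tau_{\ge t}E)^M$ lies in degrees tending to
$-\infty$. This proves the claim.

For $X(\ell,m)$ we have $\bar m(6)=2$, and $\Sus A$ is a $2$-truncation of $\Sus L_0$ by Lemma
\ref{lem:top}. This gives the result.

For $X(\ell,m,c,k)$, note that $\Sus L_0$ has an $s$-truncation $M_s$ in $\Sp^{BG}$ for every
integer $s$. Choose a point $o\in L_0$ fixed by $G$. By Lemma \ref{lem:top}, we may take
\[
0,\qquad\Sus\{o\},\qquad\Sus A,\qquad\Sus(L_0\setminus\{o\}),\qquad\Sus L_0,
\]
respectively for $s<0$, $s\in\{0,1\}$, $s=2$, $s\in\{3,4\}$ and $s\ge5$. The stable splitting of a
product of spheres gives $\Sus L\simeq\bigoplus_e\Sigma^e\Sus L_0$ in $\Sp^{BG}$, where $e$ runs
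through the list $0,\ k-2,\ c-4-k,\ c-6$. So $M=\bigoplus_e\Sigma^eM_{k-e}$ is a $k$-truncation,
and $E^L\to E^M$ has a section. This map is a direct sum of four maps, so each of them has a
section. The one with $e=k-2$ is a shift of $\iota^*$.
\end{proof}

\begin{remark}
Splittings of truncations along a stratum also govern the existence of intersection space
complexes, with rational coefficients \cite{AB}. The splitting needed here always exists
rationally.
\end{remark}

\subsection{From a splitting to the transfer}\label{sub:transfer}

For a $G$-space $T$, let $\red T\in\Sp^{BG}$ be the fibre of $\Sus T\to\Sph$. If $T$ has a fixed
base point, this is its reduced suspension spectrum. Since $G$ is abelian, $g$ acts on $G$-spaces
by $G$-maps. We can therefore form, in $\Sp^{BG}$, the endomorphism
\[
\nu=1+g+\dots+g^{\ell-1}\colon\red A\longrightarrow\red A .
\]
By Lemma \ref{lem:top}, there is a cofibre sequence in $\Sp^{BG}$,
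\begin{equation}\label{eq:cof}
\Sigma G_+\xrightarrow{\ \epsilon\ }\Sigma\Sph\xrightarrow{\ a\ }\red A
\xrightarrow{\ \partial\ }\Sigma^2G_+ ,
\end{equation}
where $a$ is the inclusion of $S^1$. The endomorphism $g$ acts on it, trivially on $\Sigma\Sph$ and
by translation on $G_+$. The map $a$ is null once the action is forgotten, since $S^1$ bounds a disc.

\begin{prop}\label{prop:transfer}
Let $\widetilde B\to B$ be a $G$-covering of a manifold. If $\iota^*\colon E^{U_0}\to E^A$ has a
section over $B$, then the transfer acts on $E$ as $\ell$ over $B$.
\end{prop}

\begin{proof}
We work with local systems on $B$. A fixed point of $A$ exhibits $E^{\red{U_0}}\to E^{\red A}$ as a
direct summand of $\iota^*$, so this map has a section as well. By Lemma \ref{lem:null},
$\nu^*\iota^*=0$, and hence $\nu^*=0$ on $E^{\red A}$.

By Lemma \ref{lem:kappa}, $\nu=a\kappa$ with $\kappa a=\ell-[G]$. Thus $\kappa^*a^*=0$. By
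\eqref{eq:cof}, it follows that $\kappa^*=\psi\,\epsilon^*$ for some map
$\psi\colon E^{\Sigma G_+}\to E^{\red A}$. Therefore
\[
(\ell-[G])^*=a^*\kappa^*=(a^*\psi)\,\epsilon^* .
\]
The local system $E^{\Sigma G_+}$ is induced from $\widetilde B$. So a map out of it is null as
soon as its pullback to $\widetilde B$ is null. Over $\widetilde B$ the map $a^*$ is null. Hence
$a^*\psi=0$, and $\ell-[G]$ acts as zero on $\Sigma^{-1}E$.
\end{proof}

The next lemma is an equivariant and stable form of the classical formula for the variation of a
cyclic branched covering; compare \cite{DK}.

\begin{lemma}\label{lem:null}
The composite $\iota\nu\colon\red A\to\red{U_0}$ is null in $\Sp^{BG}$.
\end{lemma}

\begin{proof}
Let $\eta$ be the $G$-automorphism of $U_0$ given by $w\mapsto\zeta w$. The circle action
\eqref{eq:actions}, for $0\le\theta\le2\pi/\ell$, is a $G$-homotopy from the identity to $g\eta$.
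Hence $\eta^j\iota\simeq\iota g^{-j}$, and it is enough to prove that $\sum_j\eta^j\iota=0$.

Consider the $G$-invariant subsets of $U_0$
\[
D=\{w=0\},\qquad P=\{w\in\R_{\ge0}\},\qquad
\Omega=\{w=re^{i\theta}\mid r\ge0,\ 0\le\theta\le2\pi/\ell\}.
\]
Since $w$ is a submersion, $P$ is a manifold with boundary $D$, and $\Omega$ is a manifold with
corners, with $\partial\Omega=P\cup_D\eta P$. Removing $D$ changes the homotopy type of neither $P$
nor $\Omega$. The actions \eqref{eq:actions} then show that the inclusions
$A\subset P\subset\Omega$ are homotopy equivalences.

Let $W=\C^3\setminus\{0\}$, and let $\pi\colon\Omega\to W$ forget the coordinate $w$. This map is
proper and surjective. It identifies $q$ with $\eta q$ for $q\in P$, and makes no other
identification. So $W$ is the homotopy pushout of
\[
P\xleftarrow{\ \mathrm{fold}\ }\partial\Omega\longrightarrow\Omega ,
\]
and all these maps are equivariant.

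Put $\Phi=\red P/\red D$. Two $G$-maps $u,u'\colon P\to T$ that agree on $D$ have a difference
$d(u,u')\colon\Phi\to\red T$. It is natural in $T$, and $d(u,u')+d(u',u'')=d(u,u'')$. The
difference of the two inclusions of $P$ in $\partial\Omega$ identifies $\Phi$ with the fibre of the
fold map $\red{\partial\Omega}\to\red P$. The pushout therefore gives a fibre sequence
\[
\Phi\xrightarrow{\ v\ }\red\Omega\xrightarrow{\ \pi\ }\red W,\qquad v=d(\mathrm{id}|_P,\eta|_P).
\]

The map $\pi$ in this sequence is null. Indeed, $z^\ell-xy=1$ on $\pi(A)$, so $\pi(A)$ does not meet
the $x$-axis. Moving along straight lines to the fixed point $(1,0,0)$ is thus a $G$-homotopy in $W$
from $\pi|_A$ to a constant map. It follows that $v$ has a section.

Finally, the maps $\eta^j|_P\colon P\to U_0$ all agree on $D$. In $\red{U_0}$ we get
\[
\sum_{j=0}^{\ell-1}\eta^jv=\sum_{j=0}^{\ell-1}d(\eta^j|_P,\eta^{j+1}|_P)
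=d(\mathrm{id}|_P,\eta^\ell|_P)=0 .
\]
As $v$ has a section, $\sum_j\eta^j\colon\red\Omega\to\red{U_0}$ is null. So is its restriction to
$\red A$.
\end{proof}

\begin{lemma}\label{lem:kappa}
There is a map $\kappa\colon\red A\to\Sigma\Sph$ in $\Sp^{BG}$ such that $a\kappa=\nu$ and
$\kappa a=\ell-[G]$.
\end{lemma}

\begin{proof}
On $G_+$ we have $\sum_jg^j=\tr\circ\epsilon$. Indeed, a map out of $G_+$ is determined by the
image of $1\in G$ in the underlying spectrum, and both sides send $1$ to the sum of the elements of
$G$. Hence $\partial\nu=\tr\circ\epsilon\circ\partial=0$, and $\nu=a\kappa$ for some $\kappa$.

Since $ga=a$, we have $a\kappa a=\ell a$. By \eqref{eq:cof}, the map $\kappa a-\ell$ factors through
$\epsilon$. The maps $\Sph\to G_+$ are the multiples of $\tr$, so $\kappa a=\ell+s[G]$ for some
integer $s$. Forgetting the action, $a$ is null and $[G]$ has degree $\ell$. Thus $s=-1$.
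\end{proof}

\begin{example}
For $\ell=2$, $X_0$ is the ordinary double point $xy=(z-w)(z+w)$, and $G$ exchanges its two small
resolutions. In K-theory, $2-[G]$ is $1-\xi$, where $\xi$ is the complex line bundle associated with
the covering. This class is nonzero on $B_2=\R P^3$. So no sheaf of spectra on the fivefold $X(2,2)$
extends K-theory and is locally the K-theory of the small resolutions.
\end{example}

\subsection{The classification}\label{sub:proofA}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assertion 1 implies the others by Proposition \ref{prop:EM}. Both kinds of extensions restrict to open
subsets. Each $X(\ell,m)$ is open in a projective variety, and each $X(\ell,m,c,\bar p(c))$ is open in
a compact pseudomanifold. So, under any of the assertions 2, 3 and 4, Theorem \ref{thm:obs} shows that
the transfer acts on $E$ as $\ell$ over $B_m$, for all $\ell$ and $m$. Theorem \ref{thm:B} gives
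assertion 1.
\end{proof}

\section{Intersection theories away from the small primes}\label{sec:exist}

In Section \ref{sub:lift} we lift Deligne's sheaf to the sphere spectrum, once the small primes are
inverted. The method is ordinary obstruction theory, based on the absence of $\ell$-torsion in the
first stable stems. In Section \ref{sub:sharp} we compare the resulting bound with Theorem
\ref{thm:obs}.

\subsection{Lifting Deligne's sheaf}\label{sub:lift}

Fix $n$, and an integer $N$ divisible by all primes $\ell\le(n+3)/2$. Put $\Lambda=\Z[1/N]$ and
$\Sph'=\Sph[1/N]$. The first $\ell$-torsion in $\pi_*\Sph$ is in degree $2\ell-3$. So the fibre $I$ of
$\Sph'\to H\Lambda$ is $(n+1)$-connective, and its homotopy groups are finite.

For a sheaf $F$ of $\Sph'$-modules, write $hF=H\Lambda\wedge F$. We call $F$ \emph{bounded below} if
its stalks are all $a$-connective for some $a$. A \emph{lift} of a complex $K$ of sheaves of
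$\Lambda$-modules is a bounded below $F$, with an equivalence $hF\simeq K$. The following theorem is
the precise form of Theorem \ref{thm:C}.

\begin{theo}\label{thm:exist}
Let $X$ be a pseudomanifold of dimension $n'\le n$. The complex $\IC_{\bar p}\otimes\Lambda$ has a lift
$\IS_{\bar p}$, unique up to a unique isomorphism of lifts in the homotopy category. For a spectrum $E$
on which $N$ is invertible, put $\IE_{\bar p}=\IS_{\bar p}\wedge E$.
\begin{enumerate}
\item $\IE_{\bar p}$ is an extension of $E$ of type $\bar p$.
\item In the homotopy category, it is independent of the stratification, and natural for open
embeddings, in particular for homeomorphisms.
\item If $X$ is a complex variety, $\IE_{\bar m}$ is compatible with small resolutions.
\item Let $X$ be compact and oriented, and let $\bar p$ and $\bar q$ be complementary. Assume that the
intersection pairing makes $R\Gamma(X;\IC_{\bar p}\otimes\Lambda)$ and
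$R\Gamma(X;\IC_{\bar q}\otimes\Lambda)[n']$ dual to each other, as it does under the local torsion
condition of \cite{GS}. Then
\[
\Gamma(X;\IE_{\bar q})\simeq\Sigma^{-n'}E^{\,\Gamma(X;\IS_{\bar p})} .
\]
\end{enumerate}
\end{theo}

\begin{proof}
Existence and uniqueness follow from Lemmas \ref{lem:lift} and \ref{lem:ext}.

The restriction of $\IS_{\bar p}$ to $U$ and the constant sheaf $\Sph'$ are both lifts of $\Lambda_U$, so
they are equivalent. A stalk of $\IS_{\bar p}$ is bounded below, and its homology is that of a finite
free complex in homological degrees $-n',\dots,0$. It is therefore a finite $\Sph'$-module with cells in
those degrees. So the tower $\IS_{\bar p}\wedge\tau_{\ge t}E$ satisfies Definition \ref{def:ext}, which
proves 1.

Assertion 2 holds for $\IC_{\bar p}$, and passes to the lifts by uniqueness.

If $f\colon Y\to V$ is a small resolution, then $f_*\Sph'$ is a lift of
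$Rf_*\Lambda\simeq\IC_{\bar m}\otimes\Lambda$, by (S2) and (S3). So it is equivalent to
$\IS_{\bar m}|_V$. Smashing with $E$ proves 3.

For 4, the spectrum $\Gamma(X;\IS_{\bar p})$ is a lift, over a point, of
$R\Gamma(X;\IC_{\bar p}\otimes\Lambda)$, again by (S2) and (S3). This complex has finitely generated
cohomology in degrees $0,\dots,n'$, torsion-free in degree $0$. So its lift is a finite
$\Sph'$-module, and is unique by Lemma \ref{lem:lift}. The same holds for $\bar q$. By hypothesis,
$\Gamma(X;\IS_{\bar q})$ and the $n'$-fold desuspension of the dual of $\Gamma(X;\IS_{\bar p})$ lift the
same complex, so they are equivalent. It remains to smash with $E$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $X$ be a pseudomanifold of dimension at most $n$, possibly a point.
\begin{enumerate}
\item Let $F$ and $F'$ be lifts of $K$ and $K'$. If $\Ext^i(K,K')=0$ for $i>n$, then $h$ is a bijection
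from homotopy classes of maps $F\to F'$ to $\Ext^0(K,K')$.
\item A bounded complex $K$ such that $\Ext^i(K,K)=0$ for $i>n$ has a lift.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\hom$ and $\hom_\Lambda$ for spectra of maps and of $H\Lambda$-linear maps. Suppose that
$\Ext^i(K,K')=0$ for $i>n$, and let $\pi$ be a finite $\Lambda$-module. Then $K'\otimes^L\pi$ is a finite
sum of cones of multiplications by integers on $K'$. Hence
\begin{equation}\label{eq:conn}
\hom_\Lambda(K,K'\otimes^L\pi)\ \text{ is $(-n)$-connective.}
\end{equation}

1. There is a fibre sequence
\[
\hom(F,I\wedge F')\longrightarrow\hom(F,F')\longrightarrow\hom(F,hF')=\hom_\Lambda(K,K').
\]
By (S2), $I\wedge F'$ is the limit of the tower obtained from the Postnikov tower of $I$. Its layers are
the $\Sigma^tK'\otimes^L\pi_tI$, with $t\ge n+1$. By \eqref{eq:conn}, the first term of the sequence is
$1$-connective. So the second map is bijective on $\pi_0$.

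2. Let $J$ be the fibre of the multiplication $H\Lambda\wedge H\Lambda\to H\Lambda$. It is an
$(n+2)$-connective $H\Lambda$-bimodule with finite homotopy groups. For a complex $Q$, the counit
$hQ\to Q$ has fibre $J\otimes Q$, all tensor products being over $H\Lambda$. For $s\ge0$, put
\[
Q_s=\Sigma^{-s}J^{\otimes(s+1)}\otimes K .
\]
The bimodule $\Sigma^{-s}J^{\otimes(s+1)}$ has finite homotopy groups. Its connectivity is at least $n+2$,
and tends to infinity with $s$. Using its Postnikov tower, (S2) and \eqref{eq:conn}, we see that
$\hom_\Lambda(K,Q_s)$ is connective. In particular $\Ext^1(K,Q_s)=0$.

We construct sheaves $F_s$ and fibre sequences $Q_s\to hF_s\to K$ by induction. Take $F_0=K$, with the
counit. Given $F_s$, the sequence splits. Choose a retraction $hF_s\to Q_s$, and let $F_{s+1}$ be the fibre
of the adjoint map $F_s\to Q_s$. The fibre of $hF_{s+1}\to hF_s\to K$ is the fibre of the composite
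$Q_s\to hF_s\to hQ_s$. This composite is a section of the counit, so its fibre is
$\Sigma^{-1}J\otimes Q_s=Q_{s+1}$.

Let $F=\lim F_s$. By (S2), the connectivity of the fibre of $F\to F_s$ tends uniformly to infinity. So $F$
is bounded below. Moreover $hF\to K$ factors through each $hF_s$, so its fibre is arbitrarily connective.
By (S1), $F$ is a lift of $K$.
\end{proof}

\begin{lemma}\label{lem:ext}
If $K=\IC_{\bar p}\otimes\Lambda$ on a pseudomanifold $X$ of dimension $n'$, then $\Ext^i(K,K)=0$ for
$i>n'$.
\end{lemma}

\begin{proof}
The $q$-th cohomology sheaf of Deligne's sheaf is supported in codimension at least $q$. So the
intersection cohomology of a pseudomanifold vanishes above its dimension. Let $i_S$ be the inclusion of a
stratum $S$ of codimension $c>0$, with link $L$. The complex $i_S^!K$ has locally constant cohomology, with
stalk $(\tau^{>\bar p(c)}R\Gamma(L;\IC_{\bar p}\otimes\Lambda))[-1]$. It therefore lies in degrees $\le c$.
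This last bound also holds for $c=0$.

The stalks of $i_S^*K$ are finite free complexes in degrees $\ge0$. Hence
$R\mathcal Hom(i_S^*K,i_S^!K)$ lies in degrees $\le c$. As $S$ is a manifold of dimension $n'-c$, the complex
$R\mathrm{Hom}(i_S^*K,i_S^!K)$ lies in degrees $\le n'$. Filtering $X$ by its skeleta gives a finite
filtration of $R\mathrm{Hom}(K,K)$ whose layers are products of such complexes.
\end{proof}

\begin{remark}
For $X$ compact, the uniqueness of lifts over a point shows that $\Gamma(X;\IS_{\bar p})$ is the wedge of
the Moore spectra of the intersection cohomology groups of $X$ over $\Lambda$. So in the range of Theorem
\ref{thm:exist}, the groups of the new theory are determined by intersection cohomology and by $E$. This
agrees with Theorem \ref{thm:A}, which says that no exotic theory is to be expected. What Theorem
\ref{thm:exist} provides is a local theory, natural in $E$, which is $E$ itself on manifolds.
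\end{remark}

\subsection{The primes that must be inverted}\label{sub:sharp}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The first claim is Theorem \ref{thm:exist} with $n=2d$.

For the second, let $\ell\le d-3$ be a prime not dividing $N$, and put $m=d-3\ge\ell$. Suppose that
$E[1/N]$ has an extension of either kind to a projective closure of $X(\ell,m)$. By Theorem \ref{thm:obs},
$\ell-[G]$ maps to zero in $E[1/N]^0(B_m)$. There is a map $E\to K$ preserving the unit, so it also maps to
zero in $K^0(B_m)[1/N]$.

Now $K^0(B_m)=\Z[\xi]/(\xi^\ell-1,(\xi-1)^m)$, and the image of the transfer is the class
$1+\xi+\dots+\xi^{\ell-1}$ of the regular representation; see \cite[\S2.7]{Atiyah} and
\cite[Chapter 4]{Adams}. Sending $\xi$ to $\zeta$ defines a ring map to the finite ring
$\Z[\zeta]/(\zeta-1)^m$, in which $N$ is invertible. It sends $\ell-[G]$ to $\ell$, which is a unit times
$(\zeta-1)^{\ell-1}$. This is nonzero because $m\ge\ell$, a contradiction.
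\end{proof}

\begin{remark}
The same proof applies to $\ell$-adic K-theory. So no sheaf with these coefficients on $X(\ell,\ell)$ can be
constant on the smooth locus and be, locally, the direct image along the small resolutions. In particular,
no choice of a summand in the direct image along a global resolution, as in \cite{HW}, has this local form.
\end{remark}

\appendix
\section{Recognizing Eilenberg--Mac Lane spectra by the transfer}\label{sec:app}

This appendix proves Theorem \ref{thm:B}. We let a universal ring spectrum $T$ act on $E$, and show that $T$
splits. The argument belongs to the same family as the classical splittings of the unoriented and oriented
cobordism spectra. The Steenrod operations in the cofibre of the transfer go back to D.~Kahn and S.~Priddy
\cite{KP}; we recompute those we need.

\begin{proof}[Proof of Theorem \ref{thm:B}]
For a prime $\ell$ and $m\ge1$, let $\lambda_{\ell,m}\colon\red{B_m}\to\Sph$ be the restriction of
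$[G]\colon\Sus B_m\to\Sph$ to the fibre of $\Sus B_m\to\Sph$. The constant class $\ell$ vanishes on this
fibre. So, by hypothesis, the composite of $\lambda_{\ell,m}$ with the unit of $\End(E)$ is null.

Let $C$ be the cofibre of the sum of all the $\lambda_{\ell,m}$. It is connective, and $\Sph\to C$ is an
isomorphism on $\pi_0$. The unit of $\End(E)$ extends to $C$. Let $T$ be the connective associative ring
spectrum freely generated by $C$, with unit $\Sph\to C$. Then $\pi_0T$ is the free ring on the pointed group
$(\Z,1)$, so $\pi_0T=\Z$. We obtain a ring map $T\to H\Z$. We also obtain a ring map
$T\to\tau_{\ge0}\End(E)\to\End(E)$, which makes $E$ a $T$-module.

By Lemmas \ref{lem:onto} and \ref{lem:splitT}, $T$ is a product of Eilenberg--Mac Lane spectra. Its unit
therefore factors through $\Sph\to H\Z$. Hence the identity of $E$ factors as
\[
E\longrightarrow H\Z\wedge E\longrightarrow T\wedge E\longrightarrow E .
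\]
So the Hurewicz map of $E$ is split injective.
\end{proof}

\begin{lemma}\label{lem:onto}
For every prime $\ell$, the map $H_*(T;\Fl)\to H_*(H\Z;\Fl)$ is onto.
\end{lemma}

\begin{proof}
The map is a ring map, so it is enough that it hits the indecomposables. By \cite{Milnor}, the
indecomposables of $H_*(H\Z;\Fl)$ have dimension one in the following degrees, and vanish in the others:
\begin{itemize}
\item $2\ell^i-1$, for $i\ge1$;
\item $2\ell^i-2$, for $i\ge1$ if $\ell$ is odd, and for $i=1$ if $\ell=2$.
\end{itemize}
In each of these degrees there is an operation $\theta$ which acts as a derivation on reductions of integral
classes. These are Milnor's $Q_i$ and $P^{\Delta_i}$, the latter being replaced by $Sq^2$ when $\ell=2$. The
class of $\theta$ in $H^*(H\Z;\Fl)$ thus vanishes on decomposables. So it suffices to show that each $\theta$
is nonzero on the unit class in $H^0(C;\Fl)$. For then $\theta$ pairs nontrivially with the image of some
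element of $H_*(C;\Fl)$, and this image is indecomposable.

Let $C'$ be the cofibre of $[G]\colon\Sus BG\to\Sph$. It has a class $u\in H^0(C';\Fl)$ restricting to $1$ on
$\Sph$. The cofibre of $\lambda_{\ell,m}$ maps to both $C$ and $C'$, preserving unit classes. The map to $C'$
is injective on cohomology in degrees from $2$ to $2m$, because $B_m$ is the $(2m-1)$-skeleton of $BG$. As $m$
is arbitrary, it is enough to show that $\theta u\ne0$.

The map $[G]\colon\Sus BG\to\Sph$ is obtained from $\tr\colon\Sph\to G_+$ by taking homotopy orbits. Let
$\Theta$ be the cofibre of $\epsilon\colon G_+\to\Sph$. The cofibre of $\tr$ is $\Sigma D\Theta$, where $D$
denotes the dual. Let $\xi$ be the standard complex representation of $G$. The sphere $S^\xi$ is obtained from
$\Theta$ by attaching a free $2$-cell. Dualizing, and taking homotopy orbits, we get a cofibre sequence
\[
\Sigma^{-1}\Sph\longrightarrow\Sigma BG^{-\xi}\longrightarrow C',
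\]
whose first map is the inclusion of the bottom cell of the Thom spectrum, up to sign. So $H^*(C';\Fl)$ is the
part of $H^*(\Sigma BG^{-\xi};\Fl)$ in nonnegative degrees.

Let $e\in H^1(BG;\Fl)$ be a generator and $b$ its Bockstein, so that $b=e^2$ if $\ell=2$. As a module over the
Steenrod algebra, $H^*(BG^{-\xi};\Fl)$ is the submodule $b^{-1}H^*(BG;\Fl)$ of $H^*(BG;\Fl)[b^{-1}]$. Up to a
nonzero scalar, $u$ is the suspension of $eb^{-1}$. We have $Q_ie=b^{\ell^i}$ and $Q_ib=0$. For $\ell$ odd, we
have $P^{\Delta_i}e=0$ and $P^{\Delta_i}b=b^{\ell^i}$. Hence
\[
Q_i(eb^{-1})=b^{\ell^i-1},\qquad P^{\Delta_i}(eb^{-1})=-e\,b^{\ell^i-2}\quad(\ell\text{ odd}),\qquad
Sq^2(e^{-1})=e\quad(\ell=2).
\]
None of these classes is zero.
\end{proof}

\begin{lemma}\label{lem:splitT}
Let $T$ be a connective associative ring spectrum with $\pi_0T=\Z$. Suppose that
$H_*(T;\Fl)\to H_*(H\Z;\Fl)$ is onto for every prime $\ell$. Then $T$ is a product of Eilenberg--Mac Lane
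spectra.
\end{lemma}

\begin{proof}
For $k>0$, the group $H_k(H\Z;\Z)$ is finite, and its $\ell$-primary part is killed by $\ell$ \cite{Kochman}.
This part therefore has a basis made of Bocksteins of classes in $H_{k+1}(H\Z;\Fl)$. Lift these classes to
$T$ and take their Bocksteins. We obtain lifts of the basis that are killed by $\ell$. So
$H_k(T;\Z)\to H_k(H\Z;\Z)$ is split surjective for all $k$, and it is bijective for $k=0$. An $H\Z$-module is
the sum of its shifted homotopy groups. It follows that $H\Z\wedge T\to H\Z\wedge H\Z$ has a section $\sigma$,
and $\sigma(1)=1$ on $\pi_0$.

For $a\ge0$, let $M_a$ be the $a$-fold suspension of a Moore spectrum for $\pi_aT$. Choose a map
$M_a\to\tau_{\ge a}T$ inducing the identity on $\pi_a$. Put $M=\bigoplus_aM_a$. The action of $T$ gives a map
$T\wedge M\to T$, and we consider
\[
\Psi\colon H\Z\wedge H\Z\wedge M\xrightarrow{\ \sigma\wedge M\ }H\Z\wedge T\wedge M
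\longrightarrow H\Z\wedge T .
\]
Filter $M$ by the $\bigoplus_{a'\ge a}M_{a'}$, and $T$ by the $T$-modules $\tau_{\ge a}T$. The map
$T\wedge M\to T$ respects these filtrations. On the $a$-th layer it is a map
$T\wedge M_a\to\Sigma^aH\pi_aT$ inducing the identity on $\pi_a$. As its source is $a$-connective, this map is
the composite
\[
T\wedge M_a\longrightarrow H\Z\wedge M_a\simeq\Sigma^aH\pi_aT .
\]
Since $\sigma$ is a section, $\Psi$ is an equivalence on each layer. The $a$-th steps of the filtrations are
$a$-connective, so $\Psi$ is an equivalence.

Because $\sigma(1)=1$, the Hurewicz map of $T$ in degree $a$ is the composite of
$\pi_aT=\pi_aM_a\to\pi_a(H\Z\wedge H\Z\wedge M)$ with $\Psi$. The first map is split by the projection
$M\to M_a$. So the Hurewicz map is split injective in every degree.
\end{proof}

\bigskip
\begin{center}\bf Abstract\end{center}
\noindent\textbf{Keywords}: intersection cohomology, stratified spaces, generalized cohomology, sheaves of
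spectra, small resolutions, transfer.

\medskip
Goresky and MacPherson asked which generalized cohomology theories have an intersection version. We answer this
for local theories, normalized either by an Atiyah--Hirzebruch filtration or by small resolutions. A spectrum
has such a version on all complex projective varieties if and only if it is a product of Eilenberg--Mac Lane
spectra. On pseudomanifolds, the same holds for every perversity not within distance one of the extreme ones.
The obstruction is the transfer of a cyclic covering that permutes local small resolutions. In complex dimension
$d$, every spectrum has a canonical intersection version once the primes up to $d+1$ are inverted. For
K-theory, complex cobordism and stable cohomotopy, all the primes up to $d-3$ must be inverted.

\end{document}
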